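# $C^1$-rigidity around Poisson submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mărcuț proved that a Poisson structure integrated by a Lie groupoid whose source fibers are compact and have no second cohomology is rigid around compact Poisson submanifolds, under perturbations that are small in $C^p$ with $p=7(\lfloor\dim M/2\rfloor+5)$. We show that $p=1$ suffices and that no smaller Hölder exponent does. The conjugating map is as regular as the perturbed structure, so Conn's linearization theorem holds in every class $C^r$, $r\ge1$, without loss of derivatives. The hypothesis is needed only leaf by leaf, and for Poisson manifolds of source-proper type it is also necessary. The proof is a Picard iteration.

## Introduction

A **Poisson structure** on a manifold $M$ is a bivector field $\pi$ whose bracket $\{f,g\}=\pi(df,dg)$ obeys the Jacobi identity, that is, $[\pi,\pi]=0$. This equation is of first order, so it makes sense as soon as $\pi$ is of class $C^1$. Structures are smooth unless we say otherwise. The Hamiltonian flows decompose $M$ into **symplectic leaves**, and a union of leaves is called **saturated**. The bundle $T^*M$ is a Lie algebroid, and its restriction to a leaf $S$ is a transitive Lie algebroid $A_S$.

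If $S$ is a point, $A_S$ is the isotropy Lie algebra. Conn [1] proved by the Nash–Moser method that $\pi$ can be linearized at such a point when this algebra is compact and semisimple. Crainic and Fernandes [3] gave a geometric proof, which Crainic and Mărcuț [5] extended to compact leaves. Mărcuț [10] then showed that these results come from the following rigidity property.

**Definition.** The structure $\pi$ is **$C^p$-$C^1$-rigid around** a compact submanifold $N$ if $N$ has arbitrarily small open neighborhoods $U$ with the following property. Let $O\supset N$ be open, with $\overline O\subset U$. To every Poisson structure $\tilde\pi$ on $U$ close enough to $\pi$ in the compact-open $C^p$-topology, one can assign an embedding $\psi_{\tilde\pi}$ of a neighborhood of $\overline O$ that carries $\pi|_O$ to $\tilde\pi$. Moreover, $\psi_\pi$ is the inclusion, and $\psi_{\tilde\pi}\to\psi_\pi$ in $C^1(\overline O)$ as $\tilde\pi\to\pi$ in $C^p$.

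**Theorem** (Mărcuț [10, Theorem 2]). *Suppose that $T^*M$ is integrated by a Hausdorff Lie groupoid with compact source fibers whose second de Rham cohomology vanishes. Around any compact Poisson submanifold, $\pi$ is then $C^p$-$C^1$-rigid with $p=7(\lfloor\dim M/2\rfloor+5)$, and it is determined up to isomorphism by its first jet.*

Fernandes and Mărcuț [6, Theorem 4 and Corollary 5] later showed that it is enough to have such a groupoid for $T^*M|_N$. Their proof goes through the theorem above and leaves $p$ unchanged. In finite regularity, Monnier and Zung [12] proved that Conn's theorem gives $C^k$ coordinates for structures of class $C^{2k-1}$, when $k$ is large in terms of the dimension. We know of no stronger results in either direction.

We determine the optimal $p$ and remove the loss of derivatives. Our hypothesis concerns one leaf at a time.

**Definition.** A leaf $S$ is **of Conn type** if $A_S\cong TP/G$ for a principal $G$-bundle $P\to S$ whose total space is compact and connected, with $H^2(P;\mathbb R)=0$.

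Under the hypothesis of [10], and under that of [6], every leaf in $N$ is of Conn type: take for $P$ a component of a source fiber. Below, $r$ is a real number or $\infty$, and $C^r$ is the Hölder class when $r$ is not an integer.

**Theorem 1.** *Let $(M,\pi)$ be a Poisson manifold, and let $N\subset M$ be a closed set which is a union of leaves of Conn type.*

*(a) If $N$ is a compact submanifold, then $\pi$ is $C^1$-$C^1$-rigid around $N$.*

*(b) Let $\tilde\pi$ be a Poisson structure of class $C^r$, $1\le r\le\infty$, defined near $N$ and having the same first jet as $\pi$ at the points of $N$. Then $\pi$ is carried to $\tilde\pi$ by a $C^r$-diffeomorphism between neighborhoods of $N$, which agrees with the identity to first order along $N$.*

This is a consequence of our main result, which is global and also applies to bivector fields that are not Poisson.

**Theorem 2.** *Let $(M,\pi)$ be a Poisson manifold all of whose leaves are of Conn type. In the space of $C^1$ bivector fields with the strong (Whitney) $C^1$-topology, $\pi$ has a neighborhood $\mathcal V$ on which one can define $C^1$-diffeomorphisms $\psi=\psi_{\tilde\pi}$ of $M$, with $\psi_\pi=\mathrm{id}$, such that:*

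*(a) If $S$ is a leaf of $\pi$ and $[\tilde\pi,\tilde\pi]=0$ on $\psi(S)$, then $\psi_*\pi=\tilde\pi$ on $\psi(S)$. In particular, $\psi_*\pi=\tilde\pi$ whenever $\tilde\pi$ is Poisson.*

*(b) If $\tilde\pi$ is of class $C^r$, $1\le r\le\infty$, then so is $\psi$. For each integer $k\ge1$, the map $\tilde\pi\mapsto\psi_{\tilde\pi}$ is continuous for the compact-open $C^k$-topologies.*

*(c) If $\tilde\pi$ is of class $C^k$, $k\geq 1$, and has the same $k$-jet as $\pi$ along a leaf, then $\psi$ has the $k$-jet of the identity along that leaf.*

The neighborhood $\mathcal V$ does not depend on $k$ or $r$. The regularity statements are sharp in every example of dimension at least two. Rigidity fails for perturbations that are small in $C^\sigma$, $\sigma<1$, and in general $\psi$ cannot be more regular than $\tilde\pi$ (Proposition 2.4).

The cohomological hypothesis cannot be weakened within the compact setting:

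**Theorem 3.** *Suppose that around each leaf, $(M,\pi)$ is isomorphic to the local model of a compact principal bundle (see §1.2). The following are equivalent:*

*(i) the Poisson cohomology group $H^2_\pi(M)$ vanishes;*

*(ii) all leaves are of Conn type;*

*(iii) $\pi$ is $C^1$-$C^1$-rigid around every leaf;*

*(iv) around every leaf, $\pi$ is $C^p$-$C^1$-rigid for some $p$.*

The assumption of Theorem 3 holds for all Poisson manifolds of **source-proper type**, meaning those integrated by a Hausdorff, source-connected symplectic groupoid with proper source map [4, §8]. We make no claim about non-compact leaves or non-compact isotropy.

**Organization.** Section 1 recalls the local model and deduces Theorem 1 from Theorem 2. Section 2 contains applications, the sharpness examples and the proof of Theorem 3. Section 3 proves Theorem 2. The appendix constructs the homotopy operator.

**On the proof.** We use the homotopy operator of [10], which is given by Hodge theory on the source fibers and generalizes Conn's. It gains one derivative along the fibers and none across them. Since the equation $\psi_*\pi=\tilde\pi$ contains derivatives in all directions, this seems to force a Nash–Moser scheme. The new observation is that the partial gain is enough. The main nonlinear term is a Poisson bracket $\{u,u\}$, and in any derivative of a bracket the highest derivative can be arranged to point along the leaves (Lemma 3.1). Measuring fiber derivatives in $L^q$ then lets us reach the class $C^1$.

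The iteration solves only part of the equation, and the Jacobi identity supplies the rest. This device is Kuranishi's [9]. Günther's proof of the isometric embedding theorem [7] is a precedent for replacing Nash–Moser by a contraction.

## 1. Proof of the semi-local theorem (Theorem 2 ⇒ Theorem 1)

### 1.1. The Poisson complex and source fibers

The Lie algebroid $T^*M$ has anchor $df\mapsto\{f,\cdot\}$ and bracket $[df,dg]=d\{f,g\}$. Its differential $d_\pi$ acts on the multivector fields $\mathfrak X^\bullet(M)$, with cohomology $H_\pi^\bullet(M)$.

Let $\mathcal G\rightrightarrows U$ integrate $T^*U$, with source $s$ and target $t$. Right translation identifies the tangent space of the $s$-fiber at an arrow $g$ with $T^*_{t(g)}U$. This identifies $(\mathfrak X^\bullet(U),d_\pi)$ with the complex of right-invariant forms on the $s$-fibers, with the fiberwise de Rham differential. Similarly, $H^\bullet(TP/G)=H^\bullet(P)^G$ for a principal bundle with compact group $G$.

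Call a saturated open set $U$ **admissible** if $T^*U$ is integrated by a Hausdorff Lie groupoid whose source map is a locally trivial fibration with compact connected fibers $F$ satisfying $H^2(F;\mathbb R)=0$. Saturated open subsets of admissible sets are admissible.

Suppose that $M$ is covered by admissible sets. Since $t$ is open and $s$ is proper, the saturation of an open set is open, the saturation of a compact set is compact, and each leaf has a basis of saturated neighborhoods.

### 1.2. The local model

Let $\mathrm{pr}:P\to S$ be a compact connected principal $G$-bundle over a symplectic manifold $(S,\omega_S)$, and let $\theta$ be a connection. The form $\mathrm{pr}^*\omega_S-d\langle\xi,\theta\rangle$ is symplectic on $P\times V$, for a small invariant ball $V\subset\mathfrak g^*$. The quotient Poisson manifold $P[V]=(P\times V)/G$ is the **local model** of $P$, due to Vorobjev [14]. We use the following facts from [10].

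- **(L1)** [10, §1.2] The model is integrated by the Hausdorff groupoid $(P\times P\times V)/G$, whose source map is a fibration with fiber $P$. Its cotangent algebroid is $(TP\times V)/G$. Its leaves are $S_\xi=P/G_\xi$, with $A_{S_\xi}\cong TP/G_\xi$.
- **(L2)** [10, §1.2] If $S$ is a leaf of $(M,\pi)$ with $A_S\cong TP/G$, then neighborhoods of $S$ in $M$ and in $P[V]$ can be identified so that the two Poisson structures have the same first jet along $S$.
- **(L3)** [10, Theorem 1(a)] If moreover $H^2(P)=0$, then the two structures are isomorphic around $S$.

By (L1) and (L3), a leaf of Conn type has an admissible neighborhood. The converse is clear. In particular, the union of the leaves of Conn type is open.

*Remark.* Although (L3) is proved in [10] by Nash–Moser, our results do not depend on that method. Section 3 uses only that $M$ is covered by admissible sets, and by (L1) this holds for $P[V]$ when $H^2(P)=0$. So Theorem 1(b) holds for the model, and together with (L2) it gives (L3).

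### 1.3. Proof of Theorem 2 ⇒ Theorem 1

We may replace $M$ by the union of its leaves of Conn type.

(a) Let $U$ be any relatively compact saturated open neighborhood of $N$, and apply Theorem 2 to $U$. Given $O$, let $K\subset U$ be the saturation of $\overline O$, which is compact. Choose $\chi\in C_c^\infty(U)$ equal to $1$ on an open set $W\supset K$.

For $\tilde\pi$ close to $\pi$ in the compact-open $C^1$-topology, the bivector field $\pi'=\pi+\chi(\tilde\pi-\pi)$ lies in $\mathcal V$, and $\psi_{\pi'}(K)\subset W$. If $\tilde\pi$ is Poisson, then $[\pi',\pi']=0$ on $W$. By Theorem 2(a), $\psi_{\pi'}$ carries $\pi|_K$ to $\tilde\pi$. Smoothness and continuity follow from Theorem 2(b).

(b) Put $Z=\tilde\pi-\pi$. Take a locally finite partition of unity $\{\lambda_i\}$ on $M$ with compact supports in charts. For small $t>0$, choose a smooth function $\chi_{i,t}$ which equals $1$ near $N\cap\operatorname{supp}\lambda_i$, is supported within distance $t$ of this set, and satisfies $|\chi_{i,t}|\le 1$ and $|d\chi_{i,t}|\le c_i/t$.

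On the support of $\chi_{i,t}$ we have $|DZ|=o(1)$ and $|Z|=o(t)$. Hence $\lambda_i\chi_{i,t}Z\to0$ in $C^1$ as $t\to0$. For suitable $t_i$, we therefore have
$$\pi'=\pi+\sum_i\lambda_i\chi_{i,t_i}Z\in\mathcal V .$$
This bivector field is of class $C^r$ and equals $\tilde\pi$ on an open set $W\supset N$. By Theorem 2(b) and (c), $\psi=\psi_{\pi'}$ is of class $C^r$ and is the identity to first order along $N$. The leaves contained in $\psi^{-1}(W)$ form a neighborhood of $N$, and on it $\psi_*\pi=\tilde\pi$ by Theorem 2(a). ∎

## 2. Applications, examples and the converse

### 2.1. Fixed points

Let $\mathfrak g$ be a compact Lie algebra with center of dimension at most one. It has a compact connected integration $G$ with $H^2(G)=0$, namely a simply connected group or its product with a circle. The groupoid $T^*G$ shows that all leaves of the linear Poisson manifold $\mathfrak g^*$ are of Conn type. So $\mathfrak g^*$ is globally rigid by Theorem 2, and Theorem 1(b) with $N=\{0\}$ gives:

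**Corollary 2.1.** *Let $1\le r\le\infty$. Suppose that a Poisson structure of class $C^r$ vanishes at a point, and that its linear part there is given by a compact Lie algebra with center of dimension at most one. Then the structure is linear in suitable local coordinates of class $C^r$.*

### 2.2. The Lie–Poisson sphere

Let $\mathfrak g$ be compact and semisimple. Let $\pi_{\mathbb S}$ be the Poisson structure on the unit sphere $\mathbb S\subset\mathfrak g^*$ of an invariant metric. The following was proved in [11] for $C^p$-small perturbations, with $p$ as in [10].

**Corollary 2.2.** *Every Poisson structure $\tilde\pi$ on $\mathbb S$ that is sufficiently $C^1$-close to $\pi_{\mathbb S}$ is isomorphic to $f\pi_{\mathbb S}$ for some positive Casimir function $f$.*

*Proof.* We follow [11]. In polar coordinates on $\mathbb S\times(0,\infty)$, the linear structure is $t^{-1}\pi_{\mathbb S}$. Theorem 1(a) gives an embedding $\psi$, $C^1$-close to the inclusion near $\mathbb S\times\{1\}$, which carries it to $t^{-1}\tilde\pi$. Then $\psi^{-1}(\mathbb S\times\{1\})$ is the graph of a positive function $1/f$. This graph is a Poisson submanifold, so $f$ is a Casimir, and the structure induced on the graph is $f\pi_{\mathbb S}$. ∎

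### 2.3. Sharpness

Let $G$ be compact, and let $T$ be a maximal torus of the identity component $G^0$. Identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant metric.

**Lemma 2.3.** *For $\xi$ in an open dense subset of $\mathfrak t\cap V$, the stabilizer $G_\xi$ is the centralizer $Z_G(T)$. Near $S_\xi$, the model $P[V]$ is then a product $S_\xi\times B$, with $B$ a ball and with leaves $S_\xi\times\{b\}$.*

*Proof.* The stabilizer of a regular $\xi\in\mathfrak t$ normalizes $T$. The finite group $N_G(T)/Z_G(T)$ acts faithfully on $\mathfrak t$, hence freely on an open dense subset. At a regular point of this subset, a small ball in $\mathfrak t$ is a slice for the $G$-action, and $Z_G(T)$ acts trivially on it. ∎

**Proposition 2.4.** *Let all leaves of $(M,\pi)$ be of Conn type, let $\dim M\ge2$, and let $O$ be a nonempty saturated open set.*

*(a) There are a leaf $L\subset O$ and smooth Poisson structures $\pi_t$, equal to $\pi$ outside a fixed compact subset of $O$, with the following properties. As $t\to0$, they stay bounded in $C^1$ and converge to $\pi$ in $C^\sigma$ for all $\sigma<1$. No neighborhood of $L$ in $(M,\pi_t)$ is isomorphic to an open subset of $(M,\pi)$.*

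*(b) For $1\le r<r'\le\infty$, there are Poisson structures of class $C^r$, arbitrarily $C^1$-close to $\pi$, which are not the image of $\pi$ under any $C^{r'}$-diffeomorphism.*

An embedding of $O$ that is $C^1$-close to the inclusion has $L$ in its image. So (a) shows that Theorem 1(a) fails for every Hölder exponent below $1$.

*Proof.* By (L3) and Lemma 2.3, $O$ contains an open product $L\times B$, with leaves $L\times\{b\}$ of dimension $2m$. We have $m>0$, since otherwise $P$ would be a torus with $H^2(P)=0$, and $\dim M=\dim P\le1$. The symplectic volume $\mathrm{vol}(b)$ of these leaves is smooth and positive.

If $f(b)>0$ and $f-1$ has compact support in $B$, then $f\pi$ extends to a Poisson structure on $M$. Its leaf $L\times\{b\}$ has volume $f(b)^{-m}\mathrm{vol}(b)$.

By Lemma A.1, $H^2_\pi(M)=0$, so there is a vector field $Y$ with $\mathcal L_Y\pi=\pi$. Its flow maps leaves to leaves and rescales their volumes. Consequently, no nonempty open subset of $(M,\pi)$ consists of leaves of dimension $2m$ with one and the same volume. In particular, $\dim B>0$.

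(a) Take a bump function $\chi$ equal to $1$ near $0$, and put $\pi_t=f_t\pi$, where
$$f_t(b)=1+\chi(b/t)\Big(\big(\mathrm{vol}(b)/\mathrm{vol}(0)\big)^{1/m}-1\Big).$$
Then $|f_t-1|=O(t)$ and $|df_t|=O(1)$, which gives the convergence. All leaves of $\pi_t$ near $L=L\times\{0\}$ have volume $\mathrm{vol}(0)$, and we have just seen that this cannot happen for $\pi$.

(b) Choose $f$ of class $C^r$ but not $C^{r'}$, and $C^1$-close to $1$. Suppose that $\psi_*\pi=f\pi$. The leaves of $\pi$ in $\psi^{-1}(L\times B)$ are compact and have trivial holonomy, so their volume is a smooth function there. Its composition with $\psi^{-1}$ is $f^{-m}\mathrm{vol}$. Hence $\psi$ is not of class $C^{r'}$. ∎

### 2.4. Proof of Theorem 3

Lemma A.1 gives (ii)⇒(i), Theorem 1 gives (ii)⇒(iii), and (iii)⇒(iv) is trivial. We show that each of (i) and (iv) implies

(v) $H^2(A_S)=0$ for every leaf $S$,

and that (v) implies (ii). Fix a leaf $S$ and identify a neighborhood of it with $P[V]$, where $P$ is compact and connected.

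**(i)⇒(v).** By (L1), multivector fields on $P[V]$ are equivariant families of forms on $P$ parametrized by $V$, and $d_\pi$ is the de Rham differential of $P$. Let $\beta$ be a closed invariant 2-form on $P$, and let $\chi$ be an invariant bump function on $V$ with $\chi(0)=1$. The family $\chi(\xi)\beta$ extends by zero to a $d_\pi$-closed bivector field on $M$. A primitive of it restricts at $\xi=0$ to an invariant primitive of $\beta$.

**(iv)⇒(v).** This implication was observed in [10, §2.6]. Rigidity implies that $S$ is strongly stable: every nearby Poisson structure has a nearby leaf symplectomorphic to $S$. By [2, Theorem 2.3], a strongly stable compact leaf around which $\pi$ is isomorphic to its local model satisfies $H^2(A_S)=0$.

**(v)⇒(ii).** For $\xi$ as in Lemma 2.3, (L1) gives
$$H^2(P)^{Z_G(T)}=H^2(A_{S_\xi})=0.$$
Let $G'$ be the centralizer of $G^0$ in $G$. An automorphism of $G^0$ that fixes $T$ pointwise is conjugation by an element of $T$. Therefore $Z_G(T)\subset G'G^0$.

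The identity component $D$ of $G'$ is a torus contained in $G^0$, so it is central in $G'$. If $l=[G':D]$, then $g\mapsto g^l$ is a homomorphism $G'\to D$, namely the transfer. On $D$ it is onto, with finite kernel. Its kernel $\Lambda$ is therefore finite and satisfies $\Lambda D=G'$. Being characteristic in $G'$, it is normal in $G$.

Thus $P/\Lambda$ is a compact connected principal $G/\Lambda$-bundle with Atiyah algebroid $A_S$. The group $G^0$ acts trivially on cohomology, and $Z_G(T)\subset\Lambda G^0$. Hence
$$H^2(P/\Lambda)=H^2(P)^\Lambda\subset H^2(P)^{Z_G(T)}=0.\qquad∎$$

## 3. Proof of Theorem 2

Throughout this section, $M$ is covered by admissible open sets. All functions and tensors are smooth until §3.6.

### 3.1. The norms

Embed $M$ as a closed submanifold of $\mathbb R^n$, and write $x=(x^1,\dots,x^n)$ for the inclusion. Let $\varrho:\mathcal U\to M$ be the nearest-point retraction of a tubular neighborhood, and let $\Pi=D\varrho|_M$ be the orthogonal projection onto $TM$. We extend functions on $M$ to $\mathcal U$ by composing with $\varrho$. We write $u_a=\partial u/\partial x^a$ and sum over repeated indices.

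Vector fields are now $\mathbb R^n$-valued functions, and bivector fields are functions with values in skew matrices. For $\mathbb R^n$-valued $u$ and $v$, the symbol $\{u,v\}$ denotes the matrix with entries $\{u^a,v^b\}$. Thus $\pi=\{x,x\}$. For a vector field $X$ and a bivector field $E$, we have
$$d_\pi X=\{x,X\}+\{X,x\}-D\pi(X),\qquad (d_\pi E)^{abc}=\sum_{\rm cyc}\big(\{x^a,E^{bc}\}+\pi^{bc}_lE^{al}\big).\tag{1}$$

A **fibered chart** consists of a coordinate ball $B$ in an admissible set and a trivialization $s^{-1}(B)\cong F\times B$ in which the units form $\{z_0\}\times B$. Such charts exist around every point. Let $\tau:F\times B\to M$ be the target map, and put $\hat u=u\circ\tau$. Then $\hat u(z_0,y)=u(y)$, and $\tau(F\times\{y\})$ is the leaf through $y$. The right-invariant vector fields $L^a$ defined by the forms $dx^a$ are tangent to $F$, and
$$\widehat{\{x^a,u\}}=L^a\hat u.$$
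The symbol $\partial^\alpha$ always denotes a derivative in the variable $y\in B$.

Fix $\dim M<q<\infty$. Since $\dim F=\dim M$, the space $W^{1,q}(F)$ is a Banach algebra which embeds in $C^0(F)$.

Fix a compact saturated set $K_0$, and finitely many fibered charts with compact subsets $B'\subset B$ that cover $K_0$. For a compact saturated set $K\subset K_0$, define
$$[u]_k=\sup\|\partial^\alpha\hat u(\cdot,y)\|_{L^q(F)},\qquad \|u\|_k=\sup\|\partial^\alpha\hat u(\cdot,y)\|_{W^{1,q}(F)},\qquad |u|_k=\max_{j\le k}\sup_K|D^ju|.$$
The first two suprema run over the charts, over $y\in B'\cap K$ and over $|\alpha|\le k$. Seminorms with index $-1$ are zero.

**Constants.** All constants may depend on $K_0$, but not on $K$. A constant written $C$ is **independent of $k$**. A constant $C_k$ may depend on $k$, and $C_{k,R}$ may also depend on a bound $R$. For $k\le2$ we may write $C$ in place of $C_k$.

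The chain rule, the Sobolev embedding and the identity $u(y)=\hat u(z_0,y)$ give
$$[u]_k\le\|u\|_k,\qquad |u|_k\le C_k\|u\|_k,\qquad \|u\|_k\le C_k|u|_{k+1}.\tag{2}$$
For $y\in B'\cap K$, the map $\tau(\cdot,y)$ takes values in $K$. Hence
$$\sup_F|\partial^\beta\widehat{u_a}(\cdot,y)|\le C_k|u|_k\le C_k\|u\|_k\qquad\text{for }|\beta|\le k-1.\tag{3}$$
Since $L^a$ is tangent to $F$, the Leibniz rule gives
$$[\{x^a,u\}]_k\le C\|u\|_k+C_k\|u\|_{k-1}.\tag{4}$$

Lemma A.1 provides a differential operator $\delta_\pi$ and a linear operator $h:\mathfrak X^2(M)\to\mathfrak X^1(M)$ such that
$$\delta_\pi(W-d_\pi hW)=0\qquad\text{for }W\in\mathfrak X^2(M),\tag{5}$$
$$\|h(\Pi W\Pi)\|_k\le C[W]_k+C_k[W]_{k-1}\qquad\text{for skew matrix-valued }W,\tag{6}$$
$$\|E\|_0\le C[d_\pi E]_0\qquad\text{for }E\in\mathfrak X^2(M)\text{ with }\delta_\pi E=0.\tag{7}$$

### 3.2. Estimates for brackets and compositions

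The next lemma is the key step. A bracket costs only the derivative along $F$, which is the one that $h$ restores.

**Lemma 3.1.** *We have $[\{u,v\}]_0\le C\|u\|_1\|v\|_0$, and for $k\ge1$,*
$$[\{u,v\}]_k\le C\big(\|u\|_1\|v\|_k+\|u\|_k\|v\|_1\big)+C_k\|u\|_{k-1}\|v\|_{k-1}.$$

*Proof.* We may take $u$ and $v$ real-valued, and we omit the hats. We have
$$\{u,v\}=\pi^{ab}u_av_b=u_a\{x^a,v\}=-v_b\{x^b,u\}.$$
The first inequality follows from (3) and (4). For the second, by induction on $k$ it suffices to treat $|\alpha|=k$. The Leibniz rule gives $\partial^\alpha\{u,v\}=\sum_{\beta+\gamma\le\alpha}t(\beta,\gamma)$, where
$$t(\beta,\gamma)=\frac{\alpha!}{\beta!\,\gamma!\,(\alpha-\beta-\gamma)!}\;\partial^\beta u_a\;\partial^\gamma v_b\;\partial^{\alpha-\beta-\gamma}\pi^{ab}.$$
The rows and columns of this array add up to
$$\sum_\gamma t(\beta,\gamma)=\binom\alpha\beta\partial^\beta u_a\,\partial^{\alpha-\beta}\{x^a,v\},\qquad \sum_\beta t(\beta,\gamma)=-\binom\alpha\gamma\partial^\gamma v_b\,\partial^{\alpha-\gamma}\{x^b,u\}.$$

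Put $j=0$ if $k\le2$, and $j=1$ if $k\ge3$. By inclusion–exclusion, the whole sum equals the rows with $|\beta|\le j$, plus the columns with $|\gamma|\le j$, minus the terms with $|\beta|,|\gamma|\le j$, plus the terms with $|\beta|,|\gamma|>j$.

By (3) and (4), the row $\beta=0$ has $L^q$-norm at most $C\|u\|_1\|v\|_k+C_k\|u\|_1\|v\|_{k-1}$. The column $\gamma=0$ is symmetric. Both satisfy the required bound.

Let $k\le2$. The term $t(0,0)$ is at most $C\|u\|_1\|v\|_1$. Terms with $|\beta|,|\gamma|>0$ occur only for $k=2$ and $|\beta|=|\gamma|=1$. They are multiples of
$$\partial^\beta u_a\,\pi^{ab}\,\partial^\gamma v_b=\partial^\beta u_a\big(\partial^\gamma\{x^a,v\}-v_b\,\partial^\gamma\pi^{ab}\big),$$
whose $L^q$-norm is at most $C\|u\|_2\|v\|_1$.

Let $k\ge3$. A row with $|\beta|=1$ is at most $C_k\|u\|_2\|v\|_{k-1}\le C_k\|u\|_{k-1}\|v\|_{k-1}$, and likewise for the columns. All remaining terms have $|\beta|,|\gamma|\le k-2$. By (3), they are also at most $C_k\|u\|_{k-1}\|v\|_{k-1}$. ∎

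Choose a small $\rho>0$ such that the closed $\rho$-neighborhood $K^+$ of $K_0$ in $\mathbb R^n$ lies in $\mathcal U$. Write $|Z|^+_k$ for the $C^k$-norm on $K^+$. Choose $\epsilon_0\le 1$ such that $\|X\|_1\le\epsilon_0$ implies $|X|_0\le\rho/2$. For such $X$, both $x+X$ and $\varrho(x+X)$ map $K$ into $K^+$.

In the next two statements, $X,X'$ are vector fields and $Z,Z'$ are bivector fields with
$$\|X\|_1,\ \|X'\|_1,\ |Z|_1^+,\ |Z'|_1^+\ \le\ \epsilon\le\epsilon_0 .$$
We put $Y=X-X'$ and
$$\Gamma_k=\max_{j\le k}\sup_K\big|D^jZ(x+X)-D^jZ'(x+X')\big|.$$
For $k\ge1$, we denote by $\mathcal R_k$ any quantity of the form
$$\mathcal R_k=C_{k,R}\big(1+\|X'\|_k+|Z'|^+_k\big)\big(\|Y\|_{k-1}+\Gamma_k\big),\qquad R\ge\|X\|_{k-1},\ \|X'\|_{k-1}.$$
The mean value theorem gives
$$\Gamma_0\le C\epsilon\|Y\|_0+\sup_K|(Z-Z')(x+X')|.\tag{8}$$

**Lemma 3.2.** *(a) Let $\Phi(x,\zeta)$ be smooth for $x\in M$ and $x+\zeta\in\mathcal U$, with $\Phi=0$ and $\Phi_\zeta=0$ at $\zeta=0$. Write $\Phi(X)=\Phi(x,X)$. Then*
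$$\|\Phi(X)-\Phi(X')\|_k\le\begin{cases}C\epsilon\|Y\|_k,&k=0,1,\\[2pt] C\epsilon\|Y\|_k+C_{k,R}(1+\|X'\|_k)\|Y\|_{k-1},&k\ge2.\end{cases}$$

*(b) We have $[Z(x+X)]_1\le C|Z|_1^+$, and for $k\ge1$,*
$$[Z(x+X)-Z'(x+X')]_k\le C\epsilon\|Y\|_k+\mathcal R_k.$$

*Proof.* (a) Composition with a fixed smooth function is bounded and Lipschitz on bounded subsets of the algebra $W^{1,q}(F)$, as long as the values stay in a compact convex part of its domain. By Taylor's formula, $\Phi_\zeta(x,\zeta)=\Psi(x,\zeta)\zeta$ with $\Psi$ smooth. Hence $\|\Phi_\zeta(X'+\lambda Y)\|_1\le C\epsilon$ for $0\le \lambda\le1$. The cases $k\le1$ follow from
$$\Phi(X)-\Phi(X')=\int_0^1\Phi_\zeta(X'+\lambda Y)\,Y\,d\lambda .$$

For $|\alpha|=k\ge2$, the chain rule gives
$$\partial^\alpha\widehat{\Phi(X)}=\Phi_\zeta(\hat x,\hat X)\,\partial^\alpha\hat X+\Psi_\alpha,$$
where $\Psi_\alpha$ is a smooth function of $(z,y)$ and of the $\partial^\beta\hat X$ with $|\beta|<k$. Subtract the same formula for $X'$. The result is
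$$\Phi_\zeta(\hat x,\hat X)\,\partial^\alpha\hat Y+\big(\Phi_\zeta(\hat x,\hat X)-\Phi_\zeta(\hat x,\hat X')\big)\partial^\alpha\hat X'+\big(\Psi_\alpha-\Psi'_\alpha\big).$$
In $W^{1,q}(F)$, these three terms are bounded by $C\epsilon\|Y\|_k$, by $C\|Y\|_0\|X'\|_k$ and by $C_{k,R}\|Y\|_{k-1}$, respectively. Derivatives of lower order are covered by induction.

(b) Put $A_j=D^jZ(\hat x+\hat X)$ and $A'_j=D^jZ'(\hat x+\hat X')$. For $|\alpha|=k\ge1$,
$$\partial^\alpha\big(Z(\hat x+\hat X)\big)=A_1\,\partial^\alpha(\hat x+\hat X)+\sum_{j=2}^kA_j\,m_j,$$
where $m_j$ is a polynomial in the $\partial^\beta(\hat x+\hat X)$ with $|\beta|<k$. For $k=1$ this gives the first claim. The difference of this expression and its primed version is
$$A_1\partial^\alpha\hat Y+(A_1-A_1')\,\partial^\alpha(\hat x+\hat X')+\sum_{j=2}^k\big((A_j-A_j')m_j+A_j'(m_j-m_j')\big).$$
The first term has $L^q$-norm at most $C\epsilon\|Y\|_k$. By the Sobolev embedding, $|m_j|\le C_{k,R}$ and $|m_j-m_j'|\le C_{k,R}\|Y\|_{k-1}$. So the other terms are bounded by $\mathcal R_k$. ∎

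### 3.3. The equation

Write $\tilde\pi=\pi+Z$. We look for $\psi$ in the form $\psi=\varrho(x+X)$, with $X$ a vector field. The functions
$$\Phi_1(x,\zeta)=\varrho(x+\zeta)-x-\Pi\zeta,\qquad \Phi_2(x,\zeta)=\pi(x+\zeta)-\pi(x)-D\pi(x)\zeta$$
satisfy the assumptions of Lemma 3.2(a). Put $w=\Phi_1(X)$ and $u=X+w$, so that $\psi=x+u$. The error
$$e=\{\psi,\psi\}-\tilde\pi\circ\psi=(\wedge^2d\psi)(\pi)-\tilde\pi\circ\psi$$
takes values in $\wedge^2T_{\psi}M$. Expanding it and using (1), we obtain $e=d_\pi X-\mathcal N_Z(X)$, where
$$\mathcal N_Z(X)=Z(x+X)+\Phi_2(X)-\{x,w\}-\{w,x\}-\{u,u\}.\tag{9}$$
We will find a fixed point of the map
$$\mathcal T_Z(X)=h\big(\Pi\,\mathcal N_Z(X)\,\Pi\big).$$
Note that $\mathcal T_0(0)=0$.

**Proposition 3.3.** *With the notation of §3.2,*
$$\|\mathcal T_ZX\|_1\le C\epsilon\|X\|_1+C|Z|^+_1,\tag{10}$$
$$\|\mathcal T_ZX-\mathcal T_{Z'}X'\|_0\le C\epsilon\|Y\|_0+C\,\Gamma_0,\tag{11}$$
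$$\|\mathcal T_ZX-\mathcal T_{Z'}X'\|_k\le C\epsilon\|Y\|_k+\mathcal R_k\qquad(k\ge1).\tag{12}$$

*Proof.* By (6), it suffices to prove these bounds for $\mathcal N$ in the seminorms $[\cdot]_k$. Indeed, the bound at level $k-1$ is absorbed in $\mathcal R_k$. The first term of (9) is covered by Lemma 3.2(b). The next three are covered by Lemma 3.2(a) and (4).

For the last term, put $v=u-u'$, so that
$$\{u,u\}-\{u',u'\}=\{v,v\}+\{u',v\}+\{v,u'\}.$$
By Lemma 3.2(a), $\|u'\|_1$ and $\|v\|_1$ are at most $C\epsilon$, and $\|v\|_k\le C\|Y\|_k$ for $k\le1$. Lemma 3.1 then gives the bound $C\epsilon\|Y\|_k$ for $k\le1$. Taking $X'=0$ gives what is needed for (10).

For $k\ge2$, Lemma 3.2(a) gives $\|u'\|_{k-1}\le C_{k,R}$ and
$$\|v\|_k\le C\|Y\|_k+\mathcal R_k,\qquad \|v\|_{k-1}\le C_{k,R}\|Y\|_{k-1},\qquad \|u'\|_k\le C_{k,R}(1+\|X'\|_k).$$
So Lemma 3.1 bounds the difference by
$$C\epsilon\|v\|_k+C\|u'\|_k\|v\|_1+C_{k,R}\|v\|_{k-1}\le C\epsilon\|Y\|_k+\mathcal R_k.\qquad∎$$

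### 3.4. The Picard iteration

Exhaust $M$ by compact saturated sets $M_j\subset\operatorname{int}M_{j+1}$. The sets $K_j=M_j\setminus\operatorname{int}M_{j-1}$ form a locally finite cover by compact saturated sets. Apply the preceding constructions with $K_0=K_j$, choosing the radii so that the sets $\varrho(K_j^+)$ are also locally finite.

For each $j$, fix $\epsilon=\epsilon_j$ so small that every coefficient $C\epsilon$ in (10)–(12) is at most $1/2$, also after substituting (8) in (11). We also require $\epsilon$ to be small enough for §3.5. This choice is possible because $C$ does not depend on $k$. Next choose $\eta_j\le\epsilon_j$ with $C\eta_j\le\epsilon_j/2$, where $C$ is the constant in (10). Let $\mathcal V$ be the set of all $C^1$ bivector fields $\pi+Z$ with
$$|Z|_1^+<\eta_j\quad\text{on }K_j^+,\ \text{ for all }j.$$
This set is open in the strong $C^1$-topology.

**Proposition 3.4.** *If $\pi+Z\in\mathcal V$ is smooth, then $\mathcal T_Z$ has a smooth fixed point $X_Z$, with $X_0=0$. For every compact saturated $K\subset K_j$, we have $\|X_Z\|_1\le\epsilon_j$ and*
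$$\|X_Z\|_1\le C|Z|_1^+,\qquad \|X_Z\|_k\le C_{k,R}|Z|_k^+\quad\text{if }|Z|^+_{k-1}\le R,\tag{13}$$
$$\|X_Z-X_{Z'}\|_0\le C\sup_K|(Z-Z')(x+X_{Z'})|,\tag{14}$$
$$\|X_Z-X_{Z'}\|_k\le\mathcal R_k\qquad(k\ge1).\tag{15}$$

*Proof.* Put $X^{0}=0$ and $X^{i+1}=\mathcal T_ZX^{i}$. By (10) and induction, $\|X^i\|_1\le2C|Z|_1^+\le\epsilon_j$ on every $K_j$. So all iterates are defined and smooth on $M$. By (11) and (8) with $Z'=Z$, they form a Cauchy sequence for $\|\cdot\|_0$.

Now apply (12) with $X'=0$ and $Z'=0$:
$$\|X^{i+1}\|_k\le\tfrac12\|X^i\|_k+C_{k,R'}\big(\|X^i\|_{k-1}+|Z|_k^+\big),\qquad R'=\sup_i\|X^i\|_{k-1}.$$
By induction on $k$, the iterates satisfy the bounds (13), uniformly in $i$.

By (2), the sequence converges locally uniformly and is locally bounded in every $C^k$. By the Arzelà–Ascoli theorem, it converges in $C^\infty$ on compact sets. The limit $X_Z$ satisfies (13), and it is a fixed point by (11) and (8). Finally, (14) and (15) follow by applying (11), (8) and (12) to two fixed points and absorbing the term with coefficient $1/2$. ∎

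### 3.5. The Jacobi identity

**Proposition 3.5.** *For smooth $\tilde\pi=\pi+Z\in\mathcal V$ and $\psi=\varrho(x+X_Z)$, we have*
$$\sup_K\big|\{\psi,\psi\}-\tilde\pi\circ\psi\big|\le C\sup_{\psi(K)}\big|[\tilde\pi,\tilde\pi]\big|.\tag{16}$$

*Proof.* Write $X=X_Z$. Consider the bivector fields $E=\Pi e\Pi$ and $W=\Pi\,\mathcal N_Z(X)\,\Pi$. Since $X=hW$, we have $E=d_\pi hW-W$. By (5), $\delta_\pi E=0$.

For small $\zeta$, the projection $\Pi_x$ maps $T_{\varrho(x+\zeta)}M$ isomorphically onto $T_xM$. Let $Q(x,\zeta)$ be the inverse, precomposed with $\Pi_x$. It is smooth, and $Q(x,0)=\Pi_x$. As $e$ takes values in $\wedge^2T_\psi M$, we have $e=Q(x,X)\,E\,Q(x,X)^{\top}$. Therefore
$$\|e-E\|_0\le C\epsilon\|E\|_0.\tag{17}$$

Substitute $\{\psi^b,\psi^c\}=e^{bc}+\tilde\pi^{bc}\circ\psi$ in the Jacobi identity $\sum_{\rm cyc}\{\psi^a,\{\psi^b,\psi^c\}\}=0$ of $\pi$. The chain rule gives
$$\sum_{\rm cyc}\Big(\{\psi^a,e^{bc}\}+\tilde\pi^{bc}_l(\psi)\,e^{al}\Big)=-J^{abc}\circ\psi,\qquad J^{abc}=\sum_{\rm cyc}\tilde\pi^{al}\tilde\pi^{bc}_l .$$
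Here $J$ is a constant multiple of $[\tilde\pi,\tilde\pi]$. Comparing with (1), we find
$$(d_\pi E)^{abc}=-J^{abc}\circ\psi-\sum_{\rm cyc}\Big(\{u^a,e^{bc}\}+\{x^a,(e-E)^{bc}\}+\tilde\pi^{bc}_l(\psi)\,e^{al}-\pi^{bc}_lE^{al}\Big).$$

In the seminorm $[\cdot]_0$, the first bracket is at most $C\epsilon\|E\|_0$ by Lemma 3.1. The second satisfies the same bound by (4) and (17). So does the difference of the last two terms, by (17) and because $|D\tilde\pi(\psi)-D\pi(x)|\le C\epsilon$ on $K$. Now (7) gives
$$\|E\|_0\le C\epsilon\|E\|_0+C\sup_{\psi(K)}|J|.$$
We absorb the first term on the right, and conclude by (17) and (2). ∎

### 3.6. Finite regularity and the end of the proof

**Definition of $\psi$.** Let $\pi+Z\in\mathcal V$ be of class $C^k$, with $k\ge1$ an integer. Choose smooth $Z_i$ with $\pi+Z_i\in\mathcal V$ and $Z_i\to Z$ in the compact-open $C^k$-topology. Put $X_i=X_{Z_i}$.

By (14), the $X_i$ form a Cauchy sequence for $\|\cdot\|_0$ on each $K_j$. Their limit $X_Z$ does not depend on the choice of the $Z_i$. The functions $D^lZ_i(x+X_i)$, $l\le k$, then converge uniformly on $K_j$. So the quantity $\Gamma_k$ for the pair $(i,i')$ tends to $0$ as $i,i'\to\infty$.

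By (13), the norms $\|X_i\|_k$ are bounded. Hence (15) shows successively that the sequence is Cauchy for $\|\cdot\|_1,\dots,\|\cdot\|_k$. Thus $X_Z$ is of class $C^k$, and $X_i\to X_Z$ in $C^k$ on compact sets.

Set $\psi_{\pi+Z}=\varrho(x+X_Z)$. By (13) and (2), shrinking the $\eta_j$ places $\psi$ in any prescribed strong $C^1$-neighborhood of the identity. Diffeomorphisms form an open set in this topology [8, Chapter 2, Theorem 1.7]. We may therefore assume that $\psi$ is a diffeomorphism.

**Proof of (a).** Both sides of (16) pass to the limit when $Z_i\to Z$ and $X_i\to X_Z$ in $C^1$. Take $K=S$.

**Proof of (c).** Take for $K$ the given leaf. By (14) with $Z'=0$, we have $\|X_i\|_0\le C|Z_i|_0\to0$. So $\Gamma_k$, formed for the pairs $(Z_i,X_i)$ and $(0,0)$, tends to $|Z|_k=0$. By (15) and induction on the order, $\|X_i\|_k\to0$. Hence the $k$-jet of $X_Z$ vanishes along the leaf.

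**Proof of (b).** We have already treated integer $r$ and $r=\infty$. We have also seen that $X_{Z_i}\to X_Z$ in $C^k$ for every smooth sequence $Z_i\to Z$ in $C^k$ with $\pi+Z_i\in\mathcal V$. Continuity of $Z\mapsto X_Z$ follows by a diagonal argument.

Finally, let $r=k+\sigma$ with $0<\sigma<1$, and fix a relatively compact coordinate ball $B$. Using a partition of unity and a mollifier whose moments of orders $1,\dots,k$ vanish, we obtain smooth $Z_t$, for small $t>0$, with $\pi+Z_t\in\mathcal V$ and
$$|Z_t-Z|_0^+\le ct^{k+\sigma},\qquad |Z_t|^+_k\le c,\qquad |Z_t|^+_{k+1}\le ct^{\sigma-1}$$
for the finitely many $K_j$ that meet $\overline B$. Here and below, $c$ does not depend on $t$. By (14) and (13),
$$|X_{Z_t}-X_Z|_{C^0(B)}\le ct^{k+\sigma},\qquad |X_{Z_t}|_{C^{k+1}(B)}\le ct^{\sigma-1}.$$
For $t=2^{-i}$, put $Y_i=X_{Z_t}-X_{Z_{t/2}}$. Interpolation gives $|Y_i|_{C^k(B)}\le c2^{-i\sigma}$. For $y,y'\in B$, therefore,
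$$\sum_i|D^kY_i(y)-D^kY_i(y')|\le c\sum_i\min\big(2^{-i\sigma},\,2^{i(1-\sigma)}|y-y'|\big)\le c|y-y'|^\sigma .$$
Since $X_Z$ differs from $-\sum_iY_i$ by a smooth vector field, it is of class $C^r$ on $B$. This proves Theorem 2. ∎

## Appendix. The homotopy operator

The construction below is that of the Tame Vanishing Lemma in [10]. We add two points. The operator does not depend on the groupoid, so local integrations suffice, and we keep track of the derivative gained along the fibers.

We use the following standard fact from elliptic theory (see [13, Chapter 13]). Let $F$ be a closed Riemannian manifold with $H^2(F;\mathbb R)=0$. For $1<q<\infty$ and every integer $l$, the Hodge Laplacian on 2-forms is an isomorphism $W^{l+2,q}\to W^{l,q}$.

**Lemma A.1.** *If $(M,\pi)$ is covered by admissible open sets, then $H^2_\pi(M)=0$, and there are operators $\delta_\pi$ and $h$ satisfying (5), (6) and (7).*

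*Proof.* The metric induced from $\mathbb R^n$ defines a pointwise Hodge star on $\wedge^\bullet TM$, locally and up to sign. On $j$-vector fields, put
$$\delta_\pi=(-1)^{(j+1)\dim M+1}*d_\pi*,\qquad \Delta=d_\pi\delta_\pi+\delta_\pi d_\pi .$$
These are globally defined differential operators, and no groupoid enters their definition.

Over an admissible set $U$, transport the metric of $T^*U$ to the $s$-fibers by right translations. Under the identification of §1.1, $\delta_\pi$ and $\Delta$ become the codifferential and the Hodge Laplacian of the fibers.

In a fibered chart, we obtain a family of isomorphisms $\Delta_y:W^{l+2,q}\to W^{l,q}$ on the 2-forms of $F$. It is smooth in $y$ for the operator norm, and hence so is $\Delta_y^{-1}$. By the Sobolev embedding, the fiberwise inverse preserves smooth families of forms. It preserves invariant families because right translations are isometries.

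Thus $\Delta$ is bijective on $\mathfrak X^2(U)$ for every admissible $U$. Intersections of admissible sets are admissible, so the local inverses agree on overlaps. They glue to an inverse of $\Delta$ on $\mathfrak X^2(M)$. Put $h=\delta_\pi\Delta^{-1}$. Then
$$W-d_\pi hW=\delta_\pi d_\pi\Delta^{-1}W,$$
which gives (5). If $d_\pi W=0$, the left side is killed by both $d_\pi$ and $\delta_\pi$, so it vanishes. Hence $H^2_\pi(M)=0$.

In a fibered chart, the pullback of $h(\Pi W\Pi)$ to $F\times\{y\}$ equals $H_y\hat W(\cdot,y)$. Here $H_y$ is $\delta_y\Delta_y^{-1}$, composed with the smooth bundle maps that convert matrices to 2-forms and 1-forms to vectors. So $y\mapsto H_y$ is a smooth family of bounded operators $L^q\to W^{1,q}$. In the formula
$$\partial^\alpha(H_y\hat W)=H_y\,\partial^\alpha\hat W+\sum_{\beta<\alpha}\binom\alpha\beta(\partial^{\alpha-\beta}H_y)\,\partial^\beta\hat W,$$
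the leading operator does not depend on $\alpha$. This proves (6).

Finally, let $\delta_\pi E=0$, and let $\omega$ be the 2-form that $E$ induces on $F\times\{y\}$. Uniformly for $y\in B'$,
$$\|\omega\|_{W^{1,q}}\le C\|\Delta_y\omega\|_{W^{-1,q}}=C\|\delta_yd\omega\|_{W^{-1,q}}\le C\|d\omega\|_{L^q}.$$
This is (7). ∎
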